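\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\prf}{\noindent{\bf Proof}. }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\ZFC}{\mathbf{ZFC}}
\newcommand{\ZF}{\mathbf{ZF}}
\newcommand{\ACA}{\mathbf{ACA}}
\newcommand{\LT}{\mathbf{LT}}
\newcommand{\TW}{\mathbf{TW}}
\newcommand{\crit}{\mathrm{cr}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Wf}{\mathrm{Wf}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\at}{\mathbin{@}}

\begin{document}
\title{Well ordering principles and Laver tables}
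\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if the periods in Laver's finite left-distributive tables are unbounded, then $\ZFC$ is consistent, and even 1-consistent. Thus Laver's theorem on these tables, which he derived from a large cardinal axiom, cannot be proved in $\ZFC$ unless $\ZFC$ is inconsistent. The argument is a consistency proof in the style of Gentzen, with critical points as its ordinals.
\\[1ex]
MSC 03F05 03F15 03F35 03E35 03E55 20N02
\end{abstract}

\section{Introduction}
For every $n$ there is exactly one operation $*$ on $A_n=\{1,\ldots,2^n\}$ such that
$$p*1\equiv p+1\pmod{2^n}\qquad\mbox{and}\qquad p*(q*r)=(p*q)*(p*r).$$
This is the $n$-th {\em Laver table}. Each row $q\mapsto p*q$ is periodic, and its period $\pi_n(p)$ is a power of two. Our subject is the logical strength of the $\Pi^0_2$ statement
\begin{equation}\label{LT}
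\LT:\qquad\forall k\,\exists n\;\;\pi_n(1)\geq 2^k.
\end{equation}
The sequence $\pi_n(1)$ begins $1,1,2,4,4,8,8,8,8,16$. The proof that it is unbounded came from set theory.

\begin{theorem}\label{laver} {\em (Laver \cite{La}, using a theorem of Steel)}
If there is a nontrivial elementary embedding $V_\lambda\to V_\lambda$ with $\lambda$ a limit ordinal {\em (the axiom I3)}, then $\LT$ holds.
\end{theorem}

It has been asked ever since whether the large cardinal can be dispensed with (see \cite{DJ,De}). The classical result in the negative direction is the following.

\begin{theorem} {\em (Dougherty \cite{Do}; Dougherty, Jech \cite{DJ})}
$\LT$ is not provable in primitive recursive arithmetic.
\end{theorem}

The best estimates known to us are those of Qi \cite{Qi}. They are obtained by copying finite patterns of critical points, and they reach Peano arithmetic.

We approach the question through well ordering principles. Such a principle yields a consistency proof once its ordinals can be made to control the reduction of a hypothetical derivation of the empty sequent. Our point of departure is an instance of this in which the reduction uses Buchholz' $\Omega$-rule and the ordering $\vartheta_{\mathfrak X}$ is of Bachmann-Howard type.

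\begin{theorem}\label{rv} {\em (Rathjen, Valencia Vizca\'ino \cite{RV})}
$\mathbf{RCA}_0$ proves that $\mathfrak X\mapsto\vartheta_{\mathfrak X}$ preserves well-orderings if and only if each set belongs to a countable coded $\omega$-model of bar induction.
\end{theorem}

It is suggested in \cite{RV} that ordinal bounds for cut elimination should always lead to a result of this kind. This has been borne out for $\Pi^1_1$-comprehension, its iterations and related theories \cite{RT,Fr,FR,FKM}. In those results the orderings were designed for the theory at hand. Here the ordering is given in advance, by algebra, and the task is to find a theory and a reduction procedure that fit it. The principle we use asserts the existence of a well-ordering with the following structure. It is a weak form of the embedding algebras of \cite{DJ}.

\begin{definition}\label{sys}{\em
An {\em embedding system} consists of a well-ordering $\Omega$, a nonempty set $E$ with a binary operation $\cdot$, a map $\crit:E\to\Omega$, and a strictly increasing map $\gamma\mapsto a(\gamma)$ on $\Omega$ for each $a\in E$, such that
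\begin{itemize}
\item[(E1)] $a(\gamma)=\gamma$ for $\gamma<\crit(a)$, and $a(\crit(a))>\crit(a)$,
\item[(E2)] $\crit(a\cdot b)=a(\crit(b))$,
\item[(E3)] $(a\cdot b)(a(\gamma))=a(b(\gamma))$.
\end{itemize}}
\end{definition}

\begin{theorem}[Main Theorem]\label{main}
Provably in $\ACA_0$, each of the following statements implies the next.
\begin{itemize}
\item[(i)] $\LT$.
\item[(ii)] There is an embedding system.
\item[(iii)] $\ZFC$ is 1-consistent, i.e., $\ZFC+\sigma$ is consistent for every true $\Pi^0_1$ sentence $\sigma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] If $\ZFC$ is consistent, it does not prove $\LT$. Neither does any consistent extension of $\ZFC$ by $\Pi^0_1$ sentences.
\item[(ii)] If $\ZFC+\mathrm{I3}$ is consistent, then $\LT$ is independent of $\ZFC$.
\item[(iii)] If $\LT$ holds, the function $k\mapsto\min\{n:\pi_n(1)\geq 2^k\}$ is not bounded by any provably recursive function of $\ZFC$.
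\end{itemize}
\end{corollary}
\prf If $\sigma$ is $\Pi^0_1$ and $\ZFC+\sigma$ proves $\LT$, then by Theorem \ref{main} it proves its own consistency. So (i) follows from G\"odel's second theorem, and (ii) follows from (i) and Theorem \ref{laver}. Suppose that $g$ is a bound as in (iii). The periods $\pi_n(1)$ are nondecreasing, so the $\Pi^0_1$ sentence $\sigma$ saying ``whenever $g(k)$ converges to $n$, we have $\pi_n(1)\geq2^k$'' is true. Then $\ZFC+\sigma$ is consistent and proves $\LT$, contrary to (i). \qed

Finite combinatorial statements that require large cardinals were constructed by Friedman \cite{F98}. Corollary \ref{cor} shows that such a statement had already turned up in algebra.

\subsection{An outline of the proof}
The proof passes through an auxiliary theory $\TW$ (for ``twins''), defined in Subsection \ref{tw}. It describes a well-founded relation with two elements $\mathsf a\prec\mathsf b$ that cannot be told apart using parameters below $\mathsf a$. Section \ref{s2} proves (i)$\Rightarrow$(ii), which is in substance due to Dougherty and Jech. Section \ref{s3} obtains models of set theory from a model of $\TW$. Section \ref{s4} introduces a refutation calculus in which every formula carries a tuple of ordinals from an embedding system. In Section \ref{s5} a refutation of $\TW$ is turned into a finite configuration called a clash, and every clash is shown to give rise to one of smaller height. Hence $\TW$ is consistent.

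Several ingredients have older relatives. Indiscernibility over smaller parameters is the theme of subtle cardinals (cf. \cite{F01}). Section \ref{s3} combines G\"odel's enumeration of the constructible sets \cite{Go} with an argument familiar from Ackermann's set theory \cite{Ac,Re}. Justifying a formula by a bounded transformation of its possible refutations is the idea of the $\Omega$-rule \cite{BS}; compare also \cite{Co}. Sets are handled by finite approximations that grow on demand, as in the $\varepsilon$-substitution method and in \cite{BBC}. The copying of finite configurations of ordinals occurs in \cite{Do,Qi} and in Carlson's patterns of resemblance \cite{Ca}.

\subsection{The theory $\TW$}\label{tw}
We use classical many-sorted first order logic without equality. There is a sort of individuals and, for each $n\geq1$, a sort of $n$-ary relations. Terms are variables or constants. Relation constants are called {\em names}. The {\em atoms} are $s\prec t$ and $X(t_1,\ldots,t_n)$, together with the {\em arithmetical atoms} $G_f(t_1,\ldots,t_n,t)$, where $f$ is (a definition of) an $n$-ary primitive recursive function. Over $\mathbb N$ we read $G_f$ as the graph of $f$.

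It is convenient to have just one logical operation. If $A_1,\ldots,A_m$ are formulas and $\vec v$ is a possibly empty list of variables of any sorts, then
$$\No\vec v\,(A_1,\ldots,A_m)$$
is a formula, meaning $\neg\exists\vec v\,(A_1\wedge\ldots\wedge A_m)$. We write $\neg A$ for $\No(A)$. All connectives and quantifiers can be expressed in this way. Formulas that differ only in their bound variables are identified. The {\em depth} $d(A)$ is $0$ for atoms, and the displayed formula has depth $1+\max_i d(A_i)$. A formula is {\em pure} if it contains no constants and no free relation variables.

Let $\varphi$ range over pure non-atomic formulas, with all free variables among those shown. We put
\begin{align*}
\Min(X,y)&:=\No z\,(z\prec y,\;X(z)),\\
K(X)&:=\No y\,(X(y),\;\Min(X,y)),\\
\Wf&:=\No X x\,(X(x),\;K(X)),\\
\In_\varphi(X)&:=\No\vec x\,(\varphi(\vec x),\;\neg X(\vec x)),\\
\Out_\varphi(X)&:=\No\vec x\,(X(\vec x),\;\neg\varphi(\vec x)),\\
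\Tw_\varphi(s,t)&:=\No x_1\ldots x_n\,(x_1\prec s,\ldots,x_n\prec s,\;\varphi(\vec x,s),\;\neg\varphi(\vec x,t)).
\end{align*}
With $d=d(\varphi)$, their depths are $1$, $2$, $3$, $d+1$, $d+2$ and $d+2$. The formula $K(X)$ says that $X$ has no minimal element, so $\Wf$ says that $\prec$ is well-founded.

\begin{definition}{\em
The theory $\TW$ has individual constants $\mathsf a,\mathsf b$ and a name $X_\varphi$ for each $\varphi(\vec x)$ with $\vec x$ nonempty. Its axioms are:
\begin{enumerate}
\item The {\em basic axioms}. These are $\No xyz\,(x\prec y,\,y\prec z,\,\neg\,x\prec z)$ and all pure sentences true in $\mathbb N$ of the forms $\No\vec v\,(\vec B)$ and $\No\vec v\,(\vec B,\No\vec w\,(\vec C))$, where $\vec B,\vec C$ are lists of arithmetical atoms and $\vec v,\vec w$ are individual variables.
\item $\Wf$.
\item $\In_\varphi(X_\varphi)$ and $\Out_\varphi(X_\varphi)$ for all names $X_\varphi$.
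\item $\mathsf a\prec\mathsf b$, and $\Tw_\varphi(\mathsf a,\mathsf b)$ for all $\varphi(\vec x,y)$.
\end{enumerate}}
\end{definition}

The arithmetical atoms serve only to obtain 1-consistency. A reader who is content with the consistency of $\ZFC$ may ignore them.

\section{Ordinals from Laver tables}\label{s2}
We use the following elementary facts (see \cite{La}, \cite{DJ} or \cite[Chapter X]{De}).
\begin{itemize}
\item[(L1)] Reduction modulo $2^n$ is a homomorphism $A_{n+1}\to A_n$. If it maps $p'$ to $p$, then $\pi_{n+1}(p')$ is $\pi_n(p)$ or $2\pi_n(p)$.
\item[(L2)] In $A_n$ we have $p*q=2^n$ if and only if $\pi_n(p)$ divides $q$. Moreover $\pi_n(p)\leq2^n$, with equality exactly for $p=2^n$.
\end{itemize}

\begin{proposition}\label{first} {\em (cf. \cite{DJ})}
If $\LT$ holds, there is an embedding system with $\Omega=\mathbb N$.
\end{proposition}
\prf Let $E$ be the set of terms built from a single symbol $j$ by the operation $\cdot$. Let $[a]_n$ be the value of $a$ in $A_n$ when $j$ is read as $1$, and define $o_n(a)$ by $\pi_n([a]_n)=2^{o_n(a)}$. Allowing the value $\infty$ for the moment, put
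$$\crit(a)=\sup\{n:[a]_n=2^n\},\qquad a(m)=\sup\{n:o_n(a)\leq m\}.$$
By (L1), both sets are nonempty initial segments of $\mathbb N$. The largest power of two dividing $[b]_n$ has exponent $\min(n,\crit(b))$. So by (L2), $[a\cdot b]_n=2^n$ holds if and only if $o_n(a)\leq\crit(b)$. This proves (E2) whenever $\crit(b)$ is finite.

Call $a$ {\em tame} if $\crit(a)$ and all values $a(m)$ are finite. By $\LT$, the term $j$ is tame. Let $a$ and $b$ be tame and let $m\in\mathbb N$. The term $c=(\cdots((j\cdot j)\cdot j)\cdots)\cdot j$ with $2^m$ occurrences of $j$ has $\crit(c)=m$. By (E2) and the distributive law in the tables,
$$(a\cdot b)(a(m))=\crit((a\cdot b)\cdot(a\cdot c))=\crit(a\cdot(b\cdot c))=a(b(m))<\infty.$$
Since $a(m)\geq m$ and $a\cdot b$ acts monotonically, $a\cdot b$ is tame. Hence all terms are tame, and (E2) and (E3) hold.

As $o_{n+1}(a)\leq o_n(a)+1$, we have $a(m+1)>a(m)$. Finally, (L2) shows that $o_n(a)=n$ exactly for $n\leq\crit(a)$, which gives (E1). \qed

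\subsection{Words and frames}
From now on we fix an arbitrary embedding system. Let $M$ be the set of finite words over $E$, including the empty word. A word $u=a_1\ldots a_m$ acts on $\Omega$ by $u(\gamma)=a_1(\cdots a_m(\gamma)\cdots)$, so concatenation corresponds to composition. Each word is strictly increasing, and therefore $u(\gamma)\geq\gamma$. Words act on tuples componentwise.

Let $M_\gamma$ consist of the words all of whose letters $a$ satisfy $\crit(a)\geq\gamma$. Such words fix every ordinal below $\gamma$. For $u=a_1\ldots a_m$, let $u[v]$ result from the word $v$ by replacing each letter $b$ by $a_1\cdot(a_2\cdot(\cdots(a_m\cdot b)\cdots))$. Induction on the lengths of $u$ and $v$, using (E2) and (E3), gives
\begin{equation}\label{app}
u[v](u(\delta))=u(v(\delta))\qquad\mbox{and}\qquad v\in M_\gamma\;\Rightarrow\;u[v]\in M_{u(\gamma)}.
\end{equation}

\begin{definition}{\em
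A {\em frame} is a strictly increasing tuple $p=(p_0,\ldots,p_k)$ in $\Omega$. For $d\leq k$ put $p|d=(p_0,\ldots,p_d)$. We write $p\sqsubseteq q$ if $q=v(p)$ for some $v\in M_{p_0}$.}
\end{definition}

\begin{lemma}\label{frames}
The relation $\sqsubseteq$ is reflexive and transitive. If $p\sqsubseteq q$, then $p_i\leq q_i$ for all $i$, $p|d\sqsubseteq q|d$, and $u(p)\sqsubseteq u(q)$ for every $u\in M$.
\end{lemma}
\prf For transitivity, note that $p_0\leq q_0$ implies $M_{q_0}\subseteq M_{p_0}$. If $v$ witnesses $p\sqsubseteq q$, then $u[v]$ witnesses $u(p)\sqsubseteq u(q)$ by (\ref{app}). The rest is clear. \qed

Fix $j\in E$. Put $\kappa_0=\crit(j)$ and $\kappa_{n+1}=j(\kappa_n)$, so that $\kappa_0<\kappa_1<\ldots$. Put $j_0=j$ and $j_{n+1}=j\cdot j_n$. By induction on $n$,
$$\crit(j_n)=\kappa_n\qquad\mbox{and}\qquad j_n(\kappa_m)=\kappa_{m+1}\;\mbox{ for }m\geq n.$$
We call the ordinals $\kappa_n$, the frames made of them, and the words in the letters $j_n$ {\em standard}. Standard words map standard ordinals to standard ordinals.

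\begin{lemma}\label{standard}
If $m_0<\ldots<m_d<N$, then $(\kappa_{m_0},\ldots,\kappa_{m_d})\sqsubseteq(\kappa_N,\kappa_{2N},\ldots,\kappa_{(d+1)N})$, and this is witnessed by a standard word.
\end{lemma}
\prf The required displacements $(i+1)N-m_i$ are positive and increase with $i$. Treat $i=0,\ldots,d$ in turn. If the $i$-th component is currently $\kappa_n$, apply $j_n$ exactly $(i+1)N-n$ times. This fixes the earlier components and displaces all the later ones by the same amount. \qed

\section{A model of set theory}\label{s3}
In this section we fix a model of $\TW$ and argue about it. A relation on the individuals is {\em definable} if it is defined by a pure formula, without parameters. By the axioms $\In$ and $\Out$, every definable relation is the extension of an element of the corresponding relation sort.

\begin{lemma}\label{ind}
Induction along $\prec$ holds for all formulas, with parameters of any sorts.
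\end{lemma}
\prf Let $\psi(x,\vec z)$ contain no constants. Let $\chi(x)$ say that for some $\vec z$ the property $\psi(\cdot,\vec z)$ is progressive and fails at $x$. Then $\chi$ is pure and has no minimal instance. By $\Wf$, applied to $X_\chi$, it has no instance. \qed

\begin{lemma}\label{rec}
Let $\lhd$ be a definable transitive relation along which induction holds for all formulas. Let $\psi(x,\vec y,X)$ have no constants and no further free variables, and suppose that it depends only on the values $X(x',\vec z)$ with $x'\lhd x$. Then there is a definable relation $R$ with $R(x,\vec y)\leftrightarrow\psi(x,\vec y,R)$ for all $x,\vec y$.
\end{lemma}
\prf Call $X$ {\em good at} $x$ if it satisfies the equivalence at $x$ and at all $x'\lhd x$, for all $\vec y$. By induction, two relations that are good at $x$ agree at $x$ and below. Let $Q(x,\vec y)$ say that $X(x,\vec y)$ holds for some $X$ that is good at $x$, and let $R(x,\vec y)$ be $\psi(x,\vec y,Q)$. Being definable, $R$ lies in the range of the relation quantifiers. If $R$ is good at every $x'\lhd x$, then $R$ and $Q$ agree below $x$, and so $R$ is good at $x$. Hence $R$ is good everywhere. \qed

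We compare ranks by means of the recursion
$$x\unlhd y\quad\leftrightarrow\quad\forall x'\prec x\;\exists y'\prec y\;\;x'\unlhd y'.$$
Write $x\lhd y$ for $\exists y'\prec y\;x\unlhd y'$. The usual inductions along $\prec$ show that $\unlhd$ is a linear preorder with strict part $\lhd$, and that induction holds along $\lhd$. Since $\prec$ is transitive, induction on $y$ also shows that every $x\lhd y$ is equivalent to some $y'\prec y$.

Let $(W,<)$ be the quotient ordering. In this section its elements are called ordinals. Statements about them are understood as statements about their representatives. Let $\alpha<\beta$ be the classes of $\mathsf a$ and $\mathsf b$. Every ordinal below $\alpha$ has a representative $x\prec\mathsf a$. So the axioms $\Tw_\varphi$ and $\Tw_{\neg\varphi}$ give, for every definable relation $\varphi$ on $W$,
\begin{equation}\label{transfer}
\varphi(\vec\gamma,\alpha)\;\leftrightarrow\;\varphi(\vec\gamma,\beta)\qquad\mbox{for all }\vec\gamma<\alpha.
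\end{equation}
In particular, $\alpha$ cannot be defined from smaller ordinals. Thus it is a limit.

Order the pairs of ordinals first by their maximum and then lexicographically. By recursion, let $P(\gamma)$ be the least pair that differs from $P(\gamma')$ for all $\gamma'<\gamma$. By induction this pair exists and its components are $\leq\gamma$. The function $P$ maps $\alpha$ onto $\alpha\times\alpha$, for otherwise $P(\alpha)\in\alpha\times\alpha$ would define $\alpha$ from smaller ordinals. By (\ref{transfer}), it also maps $\beta$ onto $\beta\times\beta$. Iterating $P$, we may regard each $\gamma$ as the code of a tuple of any fixed length, with components $\leq\gamma$. Tuples from $\alpha$ have codes below $\alpha$, and likewise for $\beta$.

Now fix a finite fragment of $\ZF$. We formulate $\ZF$ with separation and collection, and we let pairing, union and power set assert only the existence of a suitable superset. Choose set-theoretic formulas $\psi_1,\ldots,\psi_n$ in the variables $x,y_1,\ldots,y_m$ which include
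$$x=x,\qquad x\in y_1\vee x=y_1,\qquad x\in y_1\wedge\chi,$$
the last for each $\chi$ whose separation axiom is in the fragment.

\begin{definition}{\em
We define the relation $x\in F_\gamma$ on $W$ by recursion on $\gamma$. Call $\gamma$ {\em new} if $F_\gamma\neq F_{\gamma'}$ for all $\gamma'<\gamma$. Let $L_\delta$ be the set of new ordinals below $\delta$, with $x\in y$ interpreted as $x\in F_y$. If $\gamma$ codes $(i,\delta,\vec y)$ with $1\leq i\leq n$ and $\vec y\in L_\delta$, put
$$F_\gamma=\{x\in L_\delta:L_\delta\models\psi_i(x,\vec y)\}.$$
Otherwise put $F_\gamma=\emptyset$.}
\end{definition}

Lemma \ref{rec} applies, because $\delta\leq\gamma$ and only finitely many formulas are involved. We have $F_\gamma\subseteq L_\gamma$. So each $L_\delta$ is transitive and satisfies extensionality and foundation. If $\delta<\alpha$, every subset of $L_\delta$ defined over it by one of the $\psi_i$ is the extension of an element of $L_\alpha$. The same holds for $\beta$. In particular there is $c\in L_\beta$ with $F_c=L_\alpha$. By (\ref{transfer}), $L_\alpha$ is an elementary substructure of $L_\beta$.

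\begin{lemma}\label{subsets}
If $a\in L_\alpha$, $b\in L_\beta$ and $F_b\subseteq F_a$, then $b\in L_\alpha$.
\end{lemma}
\prf Let $b(\delta)$ be the least new $b\geq\delta$ with $F_b\subseteq F_a$, if there is one. If the lemma fails for $a$, then $b(\alpha)$ exists and is below $\beta$. By (\ref{transfer}), $b(\beta)$ exists as well, and $F_{b(\alpha)}$ and $F_{b(\beta)}$ have the same elements below $\alpha$. Both are subsets of $F_a\subseteq\alpha$, so they are equal. Since $b(\alpha)<\beta\leq b(\beta)$, this contradicts the newness of $b(\beta)$. \qed

\begin{lemma}\label{zf}
$L_\alpha$ satisfies the chosen fragment of $\ZF$.
\end{lemma}
\prf An instance of separation over $L_\alpha$ defines an element of $L_\beta$, which lies in $L_\alpha$ by Lemma \ref{subsets}. For the remaining axioms it suffices, by elementarity, to show that $c$ is a witness in $L_\beta$ for any parameters from $L_\alpha$. This is clear for pairing and union. For power set it is Lemma \ref{subsets}. For infinity, note that $L_\alpha$ contains the empty set and is closed under $y\mapsto y\cup\{y\}$. For collection, if $L_\alpha\models\forall x\in a\,\exists y\,\chi$, then $L_\beta\models\forall x\in a\,\exists y\in c\;\chi$ by elementarity. \qed

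\begin{proposition}\label{con}
If $\TW$ is consistent, then $\ZFC+\sigma$ is consistent for every true $\Pi^0_1$ sentence $\sigma$.
\end{proposition}
\prf Let $\sigma$ be $\forall n\,f(n)=0$ with $f$ primitive recursive. Consider any finite fragment of $\ZF$ that suffices to introduce $\omega$ and the functions in the definition of $f$. We show $L_\alpha\models\sigma$. Then $\ZF+\sigma$ is consistent by Lemma \ref{zf}, and so is $\ZFC+\sigma$, by passing to the constructible sets.

Write $Z(y)$ and $S(x,y)$ for the arithmetical atoms belonging to the constant zero and the successor function. For ordinals $\gamma$ and individuals $y$, define $H(\gamma,y)$ by recursion to mean
$$(\gamma=0\wedge Z(y))\;\vee\;\exists\delta<\gamma\,\exists x\,(F_\gamma=F_\delta\cup\{\delta\}\wedge H(\delta,x)\wedge S(x,y)).$$
Induction over the natural numbers of $L_\alpha$ is available for all formulas, as a case of induction on $W$. With the basic axioms $\exists y\,Z(y)$ and $\forall x\exists y\,S(x,y)$, it shows that each such number $n$ has a $y$ with $H(n,y)$.

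We claim that every function $g$ in the definition of $f$ satisfies
$$L_\alpha\models g(\vec n)=m,\quad H(n_i,x_i)\mbox{ for all }i,\quad H(m,y)\qquad\Longrightarrow\qquad G_g(\vec x,y).$$
For the identity function this follows by induction on $n$. The other initial functions follow from that case. For a composition, choose $H$-partners of the intermediate values. For a primitive recursion, do the same within an induction on the recursion variable. Each step uses only a true implication from a conjunction of arithmetical atoms to another such atom, and these are basic axioms.

If $L_\alpha\models f(n)\neq0$, we now obtain $x,y,z$ with $G_f(x,y)$ and $S(z,y)$. But $\No xyz\,(G_f(x,y),S(z,y))$ is a basic axiom, since $\sigma$ is true. \qed

\section{Refutations with frames}\label{s4}
We return to the embedding system. In this section the language may have arbitrary constants.

A {\em located formula} is an atom, or a non-atomic formula $A$ together with a frame $(p_0,\ldots,p_{d(A)})$. If $p$ is a frame with at least that many components, $A\at p$ denotes $A$ together with $p|d(A)$. For an atom, $A\at p$ is just $A$. The letter $\Gamma$ ranges over finite sets of located formulas. We write $\Gamma<\gamma$ if all components of all frames in $\Gamma$ are below $\gamma$.

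\begin{definition}{\em
We define $\Gamma\vdash_\theta$ (``$\Gamma$ is refutable below $\theta$'') inductively, for $\theta\in\Omega$. In all three rules $A$ is $\No\vec v\,(A_1,\ldots,A_m)$, $k=d(A)$ and $p=(p_0,\ldots,p_k)$.
\begin{itemize}
\item[(Ax)] If $\Gamma$ contains $A\at p$ and $A_1[\vec t/\vec v]\at p,\ldots,A_m[\vec t/\vec v]\at p$ for some terms $\vec t$, and $p_k<\theta$, then $\Gamma\vdash_\theta$.
\item[(Move)] If $A\at p\in\Gamma$, $p\sqsubseteq q$ and $\Gamma,A\at q\vdash_\theta$, then $\Gamma\vdash_\theta$.
\item[(Cut)] If $\Gamma<p_0$, the variables $\vec v$ are not free in $\Gamma$, and
$$\Gamma,A_1\at p,\ldots,A_m\at p\vdash_{p_k}\qquad\mbox{and}\qquad\Gamma,A\at p\vdash_\theta,$$
then $\Gamma\vdash_\theta$.
\end{itemize}}
\end{definition}

Thus $p_0,\ldots,p_{k-1}$ mark the place where a counterexample to $A$ is expected, and $p_k$ bounds the refutation of that counterexample. A word in $M_{p_0}$ carries this refutation to another place and leaves its side formulas where they are.

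\begin{lemma}\label{inv}
Suppose $\Gamma\vdash_\theta$. Each of the following operations yields a valid refutation with the same number of inferences.
\begin{itemize}
\item[(i)] Applying a word $u$ to all frames and bounds.
\item[(ii)] Replacing constants and free variables by terms of the same sorts.
\item[(iii)] Increasing $\theta$.
\end{itemize}
\end{lemma}
\prf Induction on the refutation. For (i) use Lemma \ref{frames} and the fact that $u$ is strictly increasing. For (ii) rename the variables $\vec v$ of a cut where necessary. \qed

\begin{proposition}\label{complete}
If all frames in $\Gamma$ are standard and the formulas of $\Gamma$ are not jointly satisfiable, then $\Gamma\vdash_{\kappa_n}$ for some $n$.
\end{proposition}
\prf First consider the rules (Ax) and (Cut) with all frames and bounds erased. We check that they are complete. Suppose that a finite set of formulas is not refutable by them. Run through all non-atomic formulas $A=\No\vec v\,(A_1,\ldots,A_m)$ of its language. At each step add either $A$, or else $A_1,\ldots,A_m$ with fresh variables for $\vec v$. By (Cut), one of the two choices leaves the set irrefutable. Let $\Delta$ be the union. Take the terms as a structure in which an atom is true exactly if it is in $\Delta$. By induction on depth, the same equivalence holds for all formulas. Indeed, if $A\in\Delta$, then no instance of $A_1,\ldots,A_m$ is contained in $\Delta$, by (Ax). If $A\notin\Delta$, then some instance is, by construction. So the given set is satisfiable.

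Hence the formulas of $\Gamma$ have a refutation without frames. We prove the proposition by induction on it, for all standard choices of frames. Choose $N>0$ with $\Gamma<\kappa_N$.

In the case of (Ax), Lemma \ref{standard} allows us to move $A$ and the non-atomic $A_i[\vec t/\vec v]$ to initial parts of the one frame $(\kappa_N,\kappa_{2N},\ldots,\kappa_{(k+1)N})$. Then (Ax) applies.

In the case of (Cut), put $p_i=\kappa_{(i+1)N}$ for $i<k$. This determines $A_1\at p,\ldots,A_m\at p$, as these formulas have depth below $k$. The induction hypothesis gives $\Gamma,A_1\at p,\ldots,A_m\at p\vdash_{\kappa_l}$, where we may assume $l>kN$. Put $p_k=\kappa_l$, apply the induction hypothesis to $\Gamma,A\at p$, and use (Cut). \qed

\section{Proof of the Main Theorem: the consistency of $\TW$}\label{s5}

\subsection{States}
Put $\kk=(\kappa_0,\kappa_1,\kappa_2)$. A {\em point} $\xi$ is a frame $(\xi_0,\xi_1,\xi_2)\sqsupseteq\kk$ together with a natural number, its {\em label}. If a word $u$ fixes $\kk$, it maps points to points by Lemma \ref{frames}; labels are left unchanged. From now on the individual constants are the points, and there are infinitely many names of each arity.

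For $\tau\in\Omega$, a point $\xi$ is {\em $\tau$-bounded} if $\xi_2<\tau$. A formula is $\tau$-bounded if it is closed and all points in it are $\tau$-bounded.

\begin{definition}\label{holds}{\em
A {\em prestate} $\St$ consists of an ordinal $\tau>\kappa_2$, a finite set $D$ of $\tau$-bounded atoms of the form $X(\vec\xi)$, and a finite set of {\em entries}. An entry is a non-atomic $\tau$-bounded located formula, marked with one of the seven kinds listed in the next definition.

A closed atom is {\em true} in $\St$ in the following cases: $\xi\prec\eta$ if $\xi_2<\eta_0$; $X(\vec\xi)$ if it belongs to $D$; an arithmetical atom if it is true of the labels. A located formula $A\at p$ {\em holds} in $\St$ if $A$ is $\tau$-bounded, and either $A$ is a true atom or there is an entry $A\at r$ with $r\sqsubseteq p|d(A)$.}
\end{definition}

By Lemma \ref{frames}, if $A\at p$ holds and $p\sqsubseteq q$, then $A\at q$ holds.

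\begin{definition}\label{state}{\em
A prestate is a {\em state} if every entry $A\at r$ satisfies the condition for its kind. Here $d$ stands for $d(\varphi)$.
\begin{itemize}
\item[(S1)] $A$ is $\No\vec v\,(A_1,\ldots,A_m)$, and there is a set $\Gamma<r_0$, all of whose members hold, such that $\Gamma,A_1\at r,\ldots,A_m\at r\vdash_{r_{d(A)}}$.
\item[(S2)] $A$ is a basic axiom.
\item[(S3)] $A$ is $\Wf$, and there is a word $g$ with $g(\kk)=r|2$ and $g(\tau)<r_3$.
\item[(S4)] $A$ is $\Min(X,\eta)$, and there is a word $g$ such that $K(X)\at g(\kk)$ holds and $g(\eta_0)\leq r_0$.
\item[(S5)] $A$ is $\Out_\varphi(X)$, $\tau<r_0$, and $\varphi(\vec\xi)\at r$ holds whenever $X(\vec\xi)\in D$. There is no other entry of this kind for the name $X$. We call this entry the {\em register} of $X$.
\item[(S6)] $A$ is $\In_\varphi(X)$, the name $X$ has a register $\Out_\varphi(X)\at t$ with $t_d<r_0$, and there is $e\in M_{t_0}$ with
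$$e(t|d)=r|d\qquad\mbox{and}\qquad e(r_1)<r_{d+1}.$$
\item[(S7)] $A$ is $\Tw_\varphi(\alpha,\beta)$ for $\tau$-bounded points $\alpha,\beta$ with $\kappa_2<\alpha_0$. Moreover $\tau<r_0$, and there are $e\in M_\tau$ and $h\in M_{\alpha_0}$ with
$$h(\alpha)=\beta,\qquad e(\tau)=h(\tau),\qquad e(r|d)=h(r|d),\qquad e(r_{d+1})<r_{d+2}.$$
\end{itemize}}
\end{definition}

Two observations will be used repeatedly. Adding an entry of kind (S1) or (S4) that meets its own condition turns a state into a state. And the only condition that can be spoiled by adding a $\tau$-bounded atom $X(\vec\xi)$ to $D$ is (S5) for the register of $X$.

Let $u$ be a word that fixes $\kk$. A {\em copy} $u\St$ of $\St$ is obtained by applying $u$ to $\tau$, to all frames and to all points, and by replacing the names one-to-one by fresh names. We write $A^u$ for the formula into which $A$ is transformed.

\begin{lemma}\label{copy}
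\begin{itemize}
\item[(i)] If $\St$ is a state and $u$ fixes $\kk$, then $u\St$ is a state. If $A\at p$ holds in $\St$, then $A^u\at u(p)$ holds in $u\St$.
\item[(ii)] The union of two states with the same $\tau$ and with no names in common is a state. Whatever holds in one of them holds in the union.
\end{itemize}
\end{lemma}
\prf (i) The word $u$ preserves boundedness, the truth of atoms and the relation $\sqsubseteq$. This gives the second claim. Condition (S1) is preserved by Lemma \ref{inv}(i),(ii). Condition (S2) is unaffected. So is (S5), since $\varphi$ is pure and the atoms in the new set $D$ are exactly the images of the old ones. In (S3), (S4), (S6) and (S7), replace the witnesses $g,e,h$ by $u[g],u[e],u[h]$ and apply (\ref{app}). In (S4), for example,
$$u[g](\kk)=u[g](u(\kk))=u(g(\kk))\quad\mbox{and}\quad u[g](u(\eta_0))=u(g(\eta_0))\leq u(r_0).$$

(ii) No name acquires a new register or new atoms in $D$, and all other requirements persist when more formulas hold. \qed

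\subsection{The reduction procedure}

\begin{definition}{\em
A {\em clash} in a state consists of a formula $A=\No\vec v\,(A_1,\ldots,A_m)$, constants $\vec t$ and a frame $p=(p_0,\ldots,p_{d(A)})$ such that $A\at p$ and all $A_i[\vec t/\vec v]\at p$ hold. We call $A$ its {\em main formula} and $p_{d(A)}$ its {\em height}.}
\end{definition}

\begin{lemma}\label{run}
If $\Gamma\vdash_\theta$ and all members of $\Gamma$ hold in a state $\St$, then some state has a clash of height below $\theta$.
\end{lemma}
\prf Use induction on the number of inferences, for all states at once. In the case of (Ax), $\St$ itself has such a clash. In the case of (Move), the new formula holds as well, and the induction hypothesis applies.

Consider a cut on $A\at p$. We may assume that $A$ is $\tau$-bounded. For by Lemma \ref{inv}(ii) we can replace its free relation variables by names, and its free individual variables and unbounded points by the point $\kk$ with label $0$. This does not change $\Gamma$. The first premise now allows us to add $A\at p$ as an entry of kind (S1). Apply the induction hypothesis to the second premise and the enlarged state. \qed

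\begin{lemma}\label{min}
If $K(X)\at g(\kk)$ and $X(\zeta)$ hold in a state, then some state has a clash of height $g(\zeta_2)$.
\end{lemma}
\prf Let $q=g(\zeta_0,\zeta_1,\zeta_2)$. Since $\zeta$ is a point, Lemma \ref{frames} gives $g(\kk)\sqsubseteq q$. So $K(X)\at q$ holds. Add $\Min(X,\zeta)\at q$ as an entry of kind (S4), with witness $g$. Together with $X(\zeta)$ it forms a clash with main formula $K(X)$ and height $q_2$. \qed

\begin{theorem}[Reduction Theorem]\label{red}
If a state has a clash of height $\theta$, then some state has a clash of height below $\theta$.
\end{theorem}
\prf Let the clash in $\St$ be given by $A$, $\vec t$ and $p$. Since $A\at p$ holds, there are an entry $A\at r$ and a word $f\in M_{r_0}$ with $f(r)=p$. We distinguish cases according to the kind of this entry, using the notation of Definition \ref{state}.

\medskip\noindent{\bf Case (S1).} Apply $f$ to the frames and bounds of the given refutation, and substitute $\vec t$ for $\vec v$. As $\Gamma<r_0$, the word $f$ fixes the frames of $\Gamma$. So Lemma \ref{inv} yields
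$$\Gamma,A_1[\vec t/\vec v]\at p,\ldots,A_m[\vec t/\vec v]\at p\vdash_\theta.$$
All these formulas hold, and Lemma \ref{run} applies.

\medskip\noindent{\bf Case (S2).} A true sentence $\No\vec v\,(\vec B)$ cannot be the main formula of a clash. So $A$ has the form $\No\vec v\,(\vec B,\No\vec w\,(\vec C))$, where we include transitivity. The atoms $\vec B[\vec t/\vec v]$ are true. Hence the atoms $\vec C[\vec t/\vec v]$ become true when $\vec w$ is replaced by points with frame $\kk$ and suitable labels. This is a clash with main formula $\No\vec w\,(\vec C[\vec t/\vec v])$ and height $p_1<p_2=\theta$.

\medskip\noindent{\bf Case (S3).} For some $X$ and $\zeta$, both $X(\zeta)$ and $K(X)\at p$ hold. The concatenation $fg$ satisfies $fg(\kk)=p|2$. By Lemma \ref{min} there is a clash of height
$$fg(\zeta_2)<fg(\tau)<f(r_3)=\theta.$$

\noindent{\bf Case (S4).} For some $\zeta$, both $\zeta\prec\eta$ and $X(\zeta)$ hold. By Lemma \ref{min} there is a clash of height
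$$g(\zeta_2)<g(\eta_0)\leq r_0\leq p_0<\theta.$$

\noindent{\bf Case (S5).} For some $\vec\xi$ we have $X(\vec\xi)\in D$, and $\neg\varphi(\vec\xi)\at p$ holds. By (S5), $\varphi(\vec\xi)\at r$ holds, and hence so does $\varphi(\vec\xi)\at p$. This is a clash with main formula $\neg\varphi(\vec\xi)$ and height $p_{d+1}<p_{d+2}=\theta$.

\medskip\noindent{\bf Case (S6).} For some $\tau$-bounded $\vec\xi$, both $\varphi(\vec\xi)\at p$ and $\neg X(\vec\xi)\at p$ hold. Put $u=f[e]$. Since $f$ fixes $t|d$, (\ref{app}) gives
$$u\in M_{t_0},\qquad u(t|d)=p|d,\qquad u(p_1)<p_{d+1}=\theta.$$
As $\tau<t_0$, the word $u$ fixes $\kk$, $\tau$ and $\vec\xi$. By Lemma \ref{copy}, $\St\cup u\St$ is a state. Let $X'$ be the name that replaces $X$ in the copy. Its register is $\Out_\varphi(X')\at u(t)$. Now $\varphi(\vec\xi)\at u(t)$ is the same located formula as $\varphi(\vec\xi)\at p$, which holds in $\St$. We may therefore add $X'(\vec\xi)$ to $D$ and still have a state. On the other hand, $\neg X'(\vec\xi)\at u(p)$ holds in $u\St$. So the new state has a clash with main formula $\neg X'(\vec\xi)$ and height $u(p_1)<\theta$.

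\medskip\noindent{\bf Case (S7).} There are points $\xi_1,\ldots,\xi_n\prec\alpha$ such that $\varphi(\vec\xi,\alpha)\at p$ and $\neg\varphi(\vec\xi,\beta)\at p$ hold. Put $u=f[e]$ and $v=f[h]$. Since $\tau<r_0$, the word $f$ fixes $\tau$, $\alpha$ and $\beta$. So (\ref{app}) gives $u\in M_\tau$, $v\in M_{\alpha_0}$ and
$$v(\alpha)=\beta,\qquad u(\tau)=v(\tau),\qquad u(p|d)=v(p|d),\qquad u(p_{d+1})<p_{d+2}=\theta.$$
Both words fix $\kk$, and they agree on $\tau$. By Lemma \ref{copy}, $u\St\cup v\St$ is a state, provided that we use disjoint sets of names for the two copies.

The frames of the points $\vec\xi$ lie below $\alpha_0$, so $v$ fixes them. The word $u$ fixes $\vec\xi$ and $\beta$, because they are $\tau$-bounded. As $\varphi$ is pure, it follows that
$$\varphi(\vec\xi,\beta)\at v(p)\;\mbox{ holds in }v\St\qquad\mbox{and}\qquad\neg\varphi(\vec\xi,\beta)\at u(p)\;\mbox{ holds in }u\St.$$
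In view of $u(p|d)=v(p|d)$, the union has a clash with main formula $\neg\varphi(\vec\xi,\beta)$ and height $u(p_{d+1})<\theta$. \qed

\begin{corollary}\label{noclash}
No state has a clash.
\end{corollary}
\prf Otherwise the heights of clashes would form a nonempty subset of $\Omega$ without a least element. \qed

\subsection{Embedding $\TW$ into a state}
Identify $\mathsf a$ and $\mathsf b$ with the points $\alpha=(\kappa_3,\kappa_4,\kappa_5)$ and $\beta=(\kappa_6,\kappa_7,\kappa_8)$, both with label $0$. They are points because they arise from $\kk$ by iterating $j$.

\begin{lemma}\label{initial}
Any finitely many axioms of $\TW$ can be given standard frames so that they all hold in one state.
\end{lemma}
\prf Put $\tau=\kappa_9$ and $D=\emptyset$. The atom $\alpha\prec\beta$ holds. The other axioms will be the entries, each of the appropriate kind.

An axiom $\Out_\varphi(X_\varphi)$ receives the frame $(\kappa_{10},\ldots,\kappa_{12+d(\varphi)})$. Then (S5) holds because $D$ is empty. We may assume that this axiom is present whenever $\In_\varphi(X_\varphi)$ is. Choose $N>10$ above all indices used so far. Any other axiom, of depth $k$ say, receives the frame
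$$r=(\kappa_N,\kappa_{2N},\ldots,\kappa_{kN},\kappa_{N'}),$$
where $N'$ will be chosen last.

For (S3), Lemma \ref{standard} gives a standard word $g$ with $g(\kk)=r|2$. For (S6), it gives a standard word $e\in M_{t_0}$ with $e(t|d)=r|d$. For (S7), take the words $h=j_3j_3j_3$ and $e=j_9j_9j_9$. Then $h\in M_{\alpha_0}$, $e\in M_\tau$ and $h(\alpha)=\beta$, and both words map $\kappa_m$ to $\kappa_{m+3}$ for $m\geq9$.

It remains to satisfy the inequalities $g(\tau)<r_3$, $e(r_1)<r_{d+1}$ and $e(r_{d+1})<r_{d+2}$ of (S3), (S6) and (S7), respectively. In each of them the right side is $\kappa_{N'}$. The left side is a standard ordinal that does not depend on $N'$; in (S6) this uses $d\geq1$. So all of them hold if $N'$ is large enough. \qed

\begin{corollary}\label{twcon}
If there is an embedding system, then $\TW$ is consistent.
\end{corollary}
\prf Suppose that finitely many axioms are not jointly satisfiable. Locate them by Lemma \ref{initial}, obtaining a set $\Gamma$ whose members hold in a state. By Proposition \ref{complete} we have $\Gamma\vdash_{\kappa_n}$ for some $n$. Lemma \ref{run} then produces a clash, contrary to Corollary \ref{noclash}. \qed

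Proposition \ref{first} is the implication (i)$\Rightarrow$(ii) of Theorem \ref{main}. Corollary \ref{twcon} and Proposition \ref{con} together give (ii)$\Rightarrow$(iii).

It remains to comment on the base theory. In $\ACA_0$ an embedding system is a countable structure coded by a set. Words, frames, refutations and prestates are finite objects, and being a state is arithmetical in the system. Hence the set of heights in Corollary \ref{noclash} exists. The completeness theorem provides a countable model of $\TW$ together with its satisfaction relation, and all inductions of Section \ref{s3} either take place inside that model or are arithmetical in that relation. So the entire argument can be carried out in $\ACA_0$. This completes the proof of Theorem \ref{main}.

\begin{remark}{\em
In contrast to Theorem \ref{rv}, our result is not an equivalence. The exact strength of $\LT$, between the 1-consistency of $\ZFC$ and the axiom I3, remains open. The theory $\TW$ records only the effect of an embedding on one point and on the points that it fixes, whereas Lemma \ref{copy} transports statements about arbitrary points. This leads us to conjecture that $\LT$ implies the consistency of $n$-huge cardinals for every $n$.}
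\end{remark}

\end{document}
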